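# Finitely many collisions for the energy critical wave maps equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider energy critical wave maps into spheres, compact Lie groups and other compact symmetric spaces, with no symmetry or smallness assumption. We show that the number of collisions in the whole history of a solution is bounded in terms of its energy. More precisely, for each $\varepsilon>0$ there is a set of at most $N(E,\varepsilon)$ spacetime points with the following property. At every time, on every disc which is small compared with its distance to this set, the solution is within $\varepsilon$ in energy of either a sum of harmonic maps moving with one velocity, or radiation moving in one direction. The estimate is uniform up to blow-up and for infinite time, and it has a version on curved spacetimes. The main tool is a time averaged Łojasiewicz inequality near arbitrary bubble trees, obtained from the Chern–Simons invariant of a loop of almost flat connections.

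## 1. Introduction

Let $\mathcal N$ be a closed, totally geodesic submanifold of the unitary group $U(d)$, with the metric $\operatorname{Re}\operatorname{tr}a^*b$. A map $u:I\times\mathbb R^2\to\mathcal N$ is a wave map if

$$\partial^\alpha J_\alpha=0,\qquad J=u^*du. \tag{1.1}$$

The energy $\frac12\int|\partial u|^2dx$ is conserved and scale invariant. Up to a constant factor in the metric, these targets include the round spheres (embedded by $x\mapsto\sum x_i\gamma_i$, with Clifford matrices $\gamma_i$), the Grassmannians and the compact simple Lie groups. By the Cartan immersion they include every compact symmetric space, up to a finite covering and a change of invariant metric which does not affect the equation.

The solitons are the Lorentz transforms $Q_\ell$, $|\ell|<1$, of nonconstant finite energy harmonic maps $Q:\mathbb R^2\to\mathcal N$. The energy of $Q_\ell$ is $\gamma_\ell E(Q)$, where $\gamma_\ell=(1-|\ell|^2)^{-1/2}$.

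For 1-equivariant maps into $\mathbb S^2$, Côte, Kenig, Lawrie and Schlag [CKLS] showed that a global degree one solution below three times the ground state energy splits into a soliton and radiation. Pillai [P] constructed such solutions whose length scale grows, decays or oscillates in a prescribed way. These results belong to the soliton resolution conjecture, which describes a single solution after an unspecified waiting time. The conjecture says nothing about how often solitons can collide, be created or annihilate before that time. This paper gives a bound for the entire evolution which depends only on the energy.

**Definition 1.1.** Fix $E,\varepsilon>0$. A wave map $u$ is *$\varepsilon$-resolved* on a disc $D$ at time $t$ if one of the following holds.

(a) For some unit vector $\omega$,
$$\int_D\big(|\partial_tu+\omega\cdot\nabla u|^2+|\omega^\perp\cdot\nabla u|^2\big)(t)\,dx\le\varepsilon .$$

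(b) For some $|\ell|<1$ and some harmonic maps $Q^1,\dots,Q^k$, $k\ge0$, with $\sum\gamma_\ell E(Q^j)\le E$,
$$\int_D\Big|\partial u(t)-\sum_j\partial Q^j_\ell(0)\Big|^2dx\le\varepsilon,\qquad \sum_{i\ne j}\int_{\mathbb R^2}|\nabla Q^i||\nabla Q^j|\,dx\le\varepsilon .$$

Thus (a) describes radiation, and (b) a decoupled bubble tree in uniform motion. Our main theorem is the following.

**Theorem 1.2.** *For all $E,\varepsilon>0$ there exist $N$ and $\delta>0$ such that the following holds. Let $I$ be any interval, and let $u$ be a smooth wave map on $I\times\mathbb R^2$ of energy at most $E$. Then there is a set $Z\subset\mathbb R^{1+2}$ of at most $N$ points such that, for every $(t,x)\in I\times\mathbb R^2$, $u$ is $\varepsilon$-resolved at time $t$ on the disc with center $x$ and radius $\delta\operatorname{dist}((t,x),Z)$.*

**Theorem 1.3.** *Let $\Sigma$ be a closed surface, and let $\mathbf g$ be a smooth Lorentzian metric on $[0,T]\times\Sigma$ with spacelike time slices. Then Theorem 1.2 holds for smooth wave maps on $I\times\Sigma$, $I\subset[0,T]$, whose energy is at most $E$ on each slice, with $N,\delta$ also depending on $\mathbf g$.*

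In Theorem 1.3, distance refers to a fixed Riemannian metric. Definition 1.1 is read in normal coordinates of the slice, with $\partial_t$ replaced by the unit normal.

The proof also gives the asymptotic behavior of a single solution inside the light cone. Call two sequences of centers and scales *orthogonal* if $\lambda_n/\lambda_n'+\lambda'_n/\lambda_n+|x_n-x_n'|/\lambda_n\to\infty$.

**Corollary 1.4.** *Let $u$ be a smooth finite energy wave map on $[0,T)\times\mathbb R^2$, and let $x_0\in\mathbb R^2$. Put $R(t)=T-t$ if $T<\infty$, and $R(t)=t$ if $T=\infty$. There is $m\in8\pi\mathbb N\cup\{0\}$ such that every sequence $t_n\to T$ has a subsequence along which, for all $\theta<1$,*
$$\Big\|\partial u(t_n)-\sum_{j=1}^k\frac1{\lambda_n^j}(\partial Q^j_{\ell_j})\Big(0,\frac{\cdot-x_n^j}{\lambda_n^j}\Big)\Big\|_{L^2(|x-x_0|<\theta R(t_n))}\to0 .$$
*Here the $Q^j_{\ell_j}$ are solitons with $\sum E(Q^j)=m$, the sequences $(x_n^j,\lambda_n^j)$ are pairwise orthogonal, and $\lambda_n^j=o(R(t_n))$.*

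*Remark 1.* The points of $Z$ are the collisions. They include the focusing of radiation, and the creation, annihilation or scattering of solitons. The interval $I$ may be infinite or end at a blow-up time. The harmonic maps in (b) depend on the disc and on the time, as they must in view of the solutions of [P].

*Remark 2.* Let $\mathfrak r(t,x)$ be the supremum of the radii of discs centered at $x$ on which $u$ is $\varepsilon$-resolved at time $t$. Theorem 1.2 gives the scale invariant a priori estimate
$$\|\mathfrak r^{-1}\|_{L^{3,\infty}(I\times\mathbb R^2)}\le C(E,\varepsilon).$$
It is a hyperbolic counterpart of the bounds on singular points of minimizing harmonic maps in three dimensions [AL, NV]. We know of no earlier estimate of this kind above the ground state energy.

*Remark 3.* The proof uses no Strichartz or null form estimates, and this is what allows Theorem 1.3. On curved backgrounds, local well-posedness is known for regularity above the energy space [GJT]. To our knowledge, even small energy regularity is open there.

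*Remark 4.* The constants $N,\delta$ come from compactness arguments and are not effective. Corollary 1.4 makes no claim about energy near the light cone, and its profiles and velocities may depend on the subsequence. Targets which are not symmetric spaces are not treated.

We now mention related work. Tao [T] proved global regularity at small energy. Sterbenz and Tataru [ST] proved regularity and uniform bounds below the ground state energy, and showed that blow-up produces a soliton. For sphere targets, Grinis [G] obtained a decomposition inside the cone along one sequence of times. Duyckaerts, Jia, Kenig and Merle [DJKM] obtained resolution at all times for blow-up solutions with energy slightly above the ground state. Equivariant soliton resolution is due to Duyckaerts, Kenig, Martel and Merle [DKMM] and to Jendrej and Lawrie [JL]; equivariant bubble towers are constructed in [HK, KP]. For the three dimensional quintic wave equation, resolution along arbitrary sequences of times was recently established by Chen, Holmer and Shen [CHS]. Łojasiewicz inequalities near bubble trees in $\mathbb S^2$, with the tension in $L^2$, are due to Topping [To] and Waldron [W].

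## 2. Notation

We write $\partial=(\partial_t,\nabla)$ and $S=t\partial_t+x\cdot\nabla$. The Minkowski metric is $\mathbf m$, with signature $(-,+,+)$. Discs are denoted $D(x,r)$, and $D_r=D(0,r)$. One-forms on the plane are identified with vector fields, and $*$ is the Hodge star. The maximal function in time is $M$, and $\langle F\rangle_r(t)$ is the mean of $F$ over $[t-r,t+r]$. Sums over $r$ are dyadic. Implicit constants may depend on $d$, the energy bound and fixed cutoffs.

The norm of the Lorentz space $L^{2,s}$ is $\|\cdot\|_{2,s}$. Recall that $\dot W^{1,1}\subset L^{2,1}$, and that $\nabla\Delta^{-1}$ maps $L^1$ to $L^{2,\infty}$ and $L^{2,1}$ to $L^\infty$. Suppose $f\in L^2$, $\operatorname{div}f=0$ and $df=dv^*\wedge dv$. The Hardy space estimate for Jacobians [CLMS, H] gives

$$\|\nabla f\|_1\lesssim\|\nabla v\|_2^2,\qquad \|f\|_{L^{2,1}(D(x,r))}\lesssim\int_{D(x,2r)}\big(|\nabla v|^2+r^{-1}|f|\big). \tag{2.1}$$

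Put $\|F\|_{r;p}=(r^{-2}\int|F|^p)^{1/p}$ and $\|F\|_{(r)}=\|F\|_{r;2}$. Define
$$\gamma_rF(x)=r\Big(r^{-2}\int_{D(x,20r)}|F|^{3/2}\Big)^{2/3},\qquad \Gamma_r(F)=\sum_{p=3,4,\infty}\|\gamma_rF\|_{r;p}.$$
Young's inequality gives $\Gamma_r(F)\lesssim\min(r^{-1/3}\|F\|_{3/2},\,r^{1/3}\|F\|_3)$. By real interpolation,

$$\|(\Gamma_r(F))_r\|_{\ell^s}\lesssim\|F\|_{2,s},\qquad1\le s\le\infty. \tag{2.2}$$

If $\bar v$ is the mean of $v$ on $D(x,2r)$, the Sobolev–Poincaré inequality gives

$$r^{-1}\int_{D(x,2r)}|v-\bar v||F|\lesssim\gamma_r(\nabla v)(x)\,\gamma_rF(x). \tag{2.3}$$

Let $\mathcal S_rF(x)$ be the supremum of $|\int\varphi F|$ over all $\varphi$ supported in $D(x,2r)$ with $\int\varphi=0$ and $|\nabla\varphi|\le r^{-2}$. Then $\sum_r\|\mathcal S_rF\|_{(r)}^2\lesssim\|F\|_2^2$; see [Wi].

Let $P_r$ be convolution with $r^{-2}(\Delta k)(\cdot/r)$, where $k\ge0$ is a bump function supported in $D_{1/2}$. There are uniformly bounded smooth multipliers $\tilde P_r$, supported where $|\xi|\sim1/r$, such that $\sum\tilde P_rP_r=1$.

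Finally, fix an odd $\Theta\in C_c^\infty(D_1;\mathbb R^2)$ with $\Theta(y)=y$ near $0$. Given $y_0$ and $r$, put $\omega(y)=\min(1,|y-y_0|/r)$. Let $Y$ be a vector field supported in $D(x,r)$, with $|Y|+r|\nabla Y|\lesssim1$. Then

$$\vartheta=rY(y_0)\cdot\Theta\Big(\frac{y-y_0}r\Big)\quad\text{satisfies}\quad |Y-\nabla\vartheta|+r^{-1}|\vartheta|\lesssim\omega . \tag{2.4}$$

Moreover $\vartheta$ has mean zero and is supported in $D(x,2r)$. The same construction applies with $\nabla^\perp$ in place of $\nabla$.

## 3. Summary of the Proof

*Counting.* It suffices to show that, around any point, all but boundedly many dyadic spacetime annuli are free of collisions. The covering argument which then bounds $Z$ is modelled on [AL, CN].

*No return.* Around a given point we use the Morawetz energy of [ST]. It is monotone only up to flux errors, and these are not summable over scales. However, its stationary values lie in $8\pi\mathbb Z$, so small errors cannot raise it to the next level. This is the principle by which Lyapunov functions control pseudo-orbits [B]. It follows that at most scales the solution consists of radiation and of point particles moving along rays.

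*Rigidity.* A collision hidden inside one particle would yield a limit whose energy stays in $|x|=o(|t|)$ in both time directions. We show that such a limit is static. As in [JL], this comes from the virial identity, which requires a power decay of the energy at large distances. The obstruction to decay is a cluster which remains for a very long time with slightly less than its quantized energy.

*The Łojasiewicz inequality.* Proposition 5.2 removes this obstruction: on time average, the distance from the energy to $8\pi\mathbb Z$ is controlled linearly by the kinetic energy. We start from the loop of flat connections attached to a harmonic map [U], whose degree is the energy [V]. For a nonharmonic map we compute the error term exactly. It is linear in $\operatorname{div}J=\partial_tJ_0$, so an integration by parts in time makes it quadratic. This would lose a logarithm, which we avoid by the correction (2.4), an idea related to the estimates of Bourgain and Brezis [BB]. Our use of Jacobian structure follows [E, LR, G].

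## 4. The energy of an almost harmonic map

In this section $v:\mathbb R^2\to\mathbb C^{d\times d}$ is smooth and bounded, unitary on $D_2$, constant outside $D_3$, and of bounded energy. Put $J=\frac12(v^*dv-dv^*v)$. Then $dJ=dv^*\wedge dv$, and $dJ+J\wedge J=0$ on $D_2$. Write $J=f+h$, where $h$ is exact, $f=*dX$ and $X(\infty)=0$. Set
$$\nu=|h|+|\nabla v|\mathbf 1_{\mathbb R^2\setminus D_1},\qquad\delta=\|\nu\|_2 .$$
Then $|\nabla v|\le|f|+\nu$. By (2.1), $\|\nabla f\|_1+\|f\|_{2,1}\lesssim1$.

For $\theta\in[0,2\pi]$ let
$$\alpha=\tfrac12(1-\cos\theta),\qquad\beta=\tfrac12\sin\theta,\qquad A=\alpha f+\beta*f .$$
Since $\alpha^2+\beta^2=\alpha$ and $d*f=0$, the curvature of $A$ is

$$\mathcal F=\alpha(df+f\wedge f)=-\alpha(f\wedge h+h\wedge f)+O(\nu^2). \tag{4.1}$$

**Lemma 4.1.** *There is $\delta_0>0$ such that, if $\delta\le\delta_0$, there is a matrix valued function $a(\theta,x)$ with $\|a\|_\infty+\|\nabla a\|_{2,1}\lesssim1$ and the following properties. Put $\mathcal K=[a,A]-\partial_\theta A$.*

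(i) *$da=\mathcal K+\tilde B$, where $\|\tilde B\|_{2,\infty}\lesssim\delta$ and $\|\tilde B\|_{2,1}\lesssim\sqrt\delta$. Moreover $|d\mathcal K|\lesssim|f|(\nu+|\tilde B|)+\nu^2$.*

(ii) *$\|P_r\mathcal K\|_2\lesssim\Gamma_r(|f|+|\nabla a|)^2+\Gamma_r(\nu)^2$.*

(iii) *For some integer $k$,*
$$\frac12\int|\nabla v|^2=8\pi k+\frac2\pi\int_0^{2\pi}\!\!\int\operatorname{tr}\big((\alpha-\beta*)\mathcal K\wedge h\big)\,d\theta+O(\delta^2).$$
*In particular, the energy is within $O(\delta)$ of $8\pi\mathbb Z$.*

(iv) *For two such maps $v,v'$, we have $\|a-a'\|_{2,\infty}\lesssim\|X-X'\|_{2,\infty}$.*

*Proof.* Since $\bar\partial^{-1}:L^{2,1}\to L^\infty$, we can solve the ordinary differential equation

$$g^{-1}\partial_\theta g=-\bar\partial^{-1}\big(g^{-1}(\partial_\theta A_{\bar z})g\big),\qquad g|_{\theta=0}=I, \tag{4.2}$$

in $L^\infty$ for as long as $g$ and $g^{-1}$ have operator norm at most $2$. Put $a=(\partial_\theta g)g^{-1}$ and $B=g^{-1}dg+g^{-1}Ag$.

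By (4.2), $\partial_\theta B_{\bar z}=[B_{\bar z},g^{-1}\partial_\theta g]$. Hence $B_{\bar z}=0$, so $B$ has type $(1,0)$ and $dB=g^{-1}\mathcal Fg$. The form $f$ is smooth on $S^2=\mathbb R^2\cup\{\infty\}$, hence so is $g$, and $g(\infty)=I$. Singular integrals are bounded on $L^{2,1}$, so $\|a\|_\infty+\|\nabla g\|_{2,1}+\|\nabla a\|_{2,1}\lesssim1$.

Let $\Xi$ be $B$ or $\partial_\theta B$. By (4.1), $\|d\Xi\|_1\lesssim\delta$, and therefore $\|\Xi\|_{2,\infty}\lesssim\delta$. Since $\Xi$ has type $(1,0)$, we have $rP_r\Xi(x)=\int\chi\,d\Xi$ for a bump function $\chi$ adapted to $D(x,r)$. This gives $\|rP_r\Xi\|_{r;3/2}\lesssim\delta$.

For a second bound, note that $\Xi$ is a sum of terms $b_1\,db_2\,b_3$, $b_1fb_3$ and $b_1(*f)b_3$. Here the $b_i$ are bounded, with gradients $O(|\nabla g|+|\nabla a|)$. In $\int d\chi\wedge\Xi$, replace $b_1,b_3$ by their means, using (2.3). Then use
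$$\int d\chi\wedge db_2=\int d\chi\wedge*f=0,\qquad\Big|\int\chi\,df\Big|\lesssim\gamma_r(\nabla v)^2 .$$
We get $\|rP_r\Xi\|_{r;3/2}\lesssim\Gamma_r(|f|+|\nabla g|+|\nabla a|)^2+\Gamma_r(\nu)^2$. By Bernstein's inequality, $\min(\delta,\Gamma^2)\le\sqrt\delta\,\Gamma$ and (2.2),
$$\|\Xi\|_{2,1}\lesssim\sum_r\|rP_r\Xi\|_{r;3/2}\lesssim\sqrt\delta .$$

Since $A^*=-A$, we have $d(g^*g)=B^*g^*g+g^*gB$. Hence $\|g^*g-I\|_\infty\lesssim\sqrt\delta$. For small $\delta_0$ the solution therefore continues to $\theta=2\pi$. There $A=0$, so $g$ is holomorphic and equals $I$.

Differentiating $dg=gB-Ag$ in $\theta$ gives $da=\mathcal K+\tilde B$, with $\tilde B=g(\partial_\theta B)g^{-1}$. The bound on $d\mathcal K=-d\tilde B$ follows from (4.1), from $(dg)g^{-1}=gBg^{-1}-A$, and from the fact that the wedge product of two $(1,0)$-forms vanishes. This proves (i). For (ii), replace $a$ by its mean and use $|rP_rf|\lesssim\gamma_r(\nabla v)^2$.

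For (iii), regard $A$ as a connection on $S^1\times S^2$ with no $d\theta$ component. The Chern–Simons integral $\int\operatorname{tr}(\mathcal A\wedge d\mathcal A+\frac23\mathcal A^3)$ changes by an element of $8\pi^2\mathbb Z$ under the gauge transformation $g$. For $A$ it equals
$$-\iint\operatorname{tr}(A\wedge\partial_\theta A)\,d\theta=-\frac\pi2\int|f|^2 .$$
For the transformed connection $B+g^{-1}\partial_\theta g\,d\theta$ it equals $2\iint\operatorname{tr}(a\mathcal F)\,d\theta$, because $B\wedge B=B\wedge\partial_\theta B=0$. With (4.1), this gives
$$\frac12\int|f|^2=8\pi k+\frac2\pi\iint\operatorname{tr}(\alpha[a,f]\wedge h)\,d\theta+O(\delta^2).$$
Now $\alpha[a,f]=(\alpha-\beta*)(\mathcal K+\partial_\theta A)$. The $\theta$ integral of $(\alpha-\beta*)\partial_\theta A$ is a multiple of $*f$, and $\int\operatorname{tr}(*f\wedge h)=0$. Finally, $\int|f|^2=\int|\nabla v|^2+O(\delta^2)$. This proves (iii).

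For (iv), note that $A_{\bar z}$ is a multiple of $\bar\partial X$. If $b_1,b_2$ are bounded, with gradients bounded in $L^{2,1}$, the Leibniz rule gives
$$\|\bar\partial^{-1}(b_1\bar\partial(X-X')b_2)\|_{2,\infty}\lesssim\|X-X'\|_{2,\infty}.$$
Apply this to $\bar\partial(g^{-1}g')=g^{-1}(A-A')_{\bar z}\,g'$ to bound $g-g'$ in $L^{2,\infty}$. Then apply it to the difference of the two equations (4.2). ∎

## 5. Averaging in time

On $\mathcal Q=[-4,4]\times D_4$, with coordinates $(t,y)$, fix a model metric
$$e^{2\iota t}\big(-dt^2+\Omega(y)^2dy^2\big),\qquad\iota\in\{0,1\},$$
with $\Omega$ smooth and positive. Let $w:\mathcal Q\to U(d)$ be a smooth wave map for a metric within a small distance $\eta$ of the model in $C^1$, with bounded energy on time slices. Put
$$K(t)=\eta+\int_{D_4}|w_t|^2,\qquad J=w^*\nabla w,\qquad J_0=w^*w_t .$$
The equation, and the equality of mixed partial derivatives, give

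$$\operatorname{div}J=\partial_tG+\iota G+\operatorname{div}R,\qquad\|G\|_2\lesssim\sqrt K,\quad\|R\|_2\lesssim\eta, \tag{5.1}$$
$$\partial_tJ=\nabla J_0+W,\qquad W=w_t^*\nabla w-\nabla w^*w_t. \tag{5.2}$$

The energy density is $\mathfrak e=(1+O(\eta))\frac12(\Omega^2|w_t|^2+|\nabla w|^2)$. It satisfies
$$\partial_t\mathfrak e=\operatorname{div}O(|w_t||\nabla w|+\eta\mathfrak e)+O(|w_t|^2+\eta\mathfrak e).$$
Hence, if $0\le\varphi\le1$ has compact support in $D_4$ and $|\nabla\varphi|\lesssim1/r$ with $r\le1$,

$$\Big|\frac d{dt}\int\varphi\,\mathfrak e\Big|+\Big|\frac d{dt}\Big(\int\varphi^2\mathfrak e\Big)^{1/2}\Big|\lesssim\frac{\sqrt K}r . \tag{5.3}$$

Below, $r\le r_0$ for a small fixed $r_0$, and functions are extended by zero when we take maximal functions or averages.

### 5.1. The tension

**Lemma 5.1.** $\displaystyle\int_{-3}^3\|\operatorname{div}J\|^2_{H^{-1}(D_{7/2})}\,dt\lesssim\int_{-4}^4K\,dt$.

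*Proof.* Let $\phi$ be a cutoff supported in the interior of $\mathcal Q$. To estimate $\phi\operatorname{div}J$ in $L^2_tH^{-1}_y$, use (5.1) at frequencies $|\tau|\le\langle\xi\rangle$. At frequencies $|\tau|\ge\langle\xi\rangle$, use $\partial_t\operatorname{div}J=\Delta J_0+\operatorname{div}W$. This reduces the lemma to
$$\|\phi W\|^2_{H^{-1}(\mathbb R^3)}\lesssim\int K .$$
The left side is at most $C\sum_{r\le r_0}\int\|m_r(t,\cdot)\|_{(r)}^2dt$, where $m_r(t,x)=r^{-1}|\iint\chi W|$ and $\chi$ is $\phi$ times a fixed nonnegative bump adapted to the ball of radius $r$ around $(t,x)$. We give two bounds for $m_r$.

First, let $\bar w(s)$ be the mean of $w(s)$ on $D(x,2r)$, and let $\tilde w=w-\bar w$. Then
$$W=\partial_t(\tilde w^*\nabla\tilde w)-\nabla(\tilde w^*\tilde w_t)+O(|\bar w_t||\nabla w|).$$
By (2.3),
$$\|m_r\|_{(r)}\lesssim\langle\Gamma_r(\partial w)^2\rangle_r. \tag{5.4}$$

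Second, let $\varphi$ equal $1$ on $D(x,2r)$ and be supported in $D(x,3r)$. Put $n(s,y_0)=(\int\varphi^2\omega^2\mathfrak e(s))^{1/2}$, and choose $y_0$ to minimize $n(t,\cdot)$. By (5.3), for $|s-t|\le r$,
$$n(s,y_0)\le\min n(s,\cdot)+C\langle\sqrt K\rangle_r(t).$$
Apply (2.4) at each time $s$, with this fixed $y_0$, to $\chi$ times a coordinate vector. By (5.1) and (5.2),
$$\iint\nabla\vartheta\cdot W=\iint\big((\iota\vartheta_t-\vartheta_{tt})G-\nabla\vartheta_t\cdot R+\Delta\vartheta\,J_0\big).$$
All these test functions have spatial mean zero, so this term contributes $\langle\mathcal S_rG+\mathcal S_rR+\mathcal S_rJ_0\rangle_r$ to $m_r$. The remainder contributes $\langle\|w_t\|_{L^2(D(x,2r))}\,n(\cdot,y_0)\rangle_r$.

In the minimum we may take any $y\in D(x,2r)$ as a competitor. Therefore
$$\sum_r\big\|\,\|w_t(s)\|_{L^2(D(\cdot,2r))}\min n(s,\cdot)\big\|_{(r)}^2\lesssim\int|w_t(s,y)|^2\sum_r\int_{D(y,5r)}\frac{|y'-y|^2}{r^2}\mathfrak e(s,y')\,dy'dy\lesssim K(s).$$
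Thus
$$\|m_r\|_{(r)}\lesssim\langle\varsigma_r\rangle_r+\langle\sqrt K\rangle_r^2,\qquad\text{where }\int\sum_r\varsigma_r^2\,dt\lesssim\int K .$$
It remains to combine the last term with (5.4):
$$\min\big(\langle\sqrt K\rangle_r^2,\langle\Gamma_r(\partial w)^2\rangle_r\big)^2\lesssim\big\langle(M\sqrt K)^2\,\Gamma_r(\partial w)^2\big\rangle_r .$$
Sum in $r$ and integrate in $t$, using (2.2) and the maximal theorem. ∎

### 5.2. The Łojasiewicz inequality

Fix $0\le\zeta\in C_c^\infty(-1,1)$ with integral $1$, and a cutoff $0\le\chi\le1$ which equals $1$ on $D_2$ and is supported in $D_3$. Set
$$\kappa=\int_{-4}^4\Big(K+\int_{D_4\setminus D_1}|\nabla w|^2\Big)dt,\qquad\mu=\iint_{\mathcal Q}|y|^2|\nabla w|^2 .$$

**Proposition 5.2.** $\displaystyle\operatorname{dist}\Big(\iint\zeta\chi\,\mathfrak e,\ 8\pi\mathbb Z\Big)\lesssim\kappa+\sqrt{\kappa\mu}$.

We may assume that $\kappa$ is small. Let $c(t)$ be the mean of $w(t)$ on $D_4\setminus D_1$, and put $v=c+\chi(w-c)$. We apply Section 4 to $v(t)$, writing $J^v$ for its current.

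We have $J^v=\chi J+R'$, where $R'$ is supported in $D_3\setminus D_2$ and $\|R'\|_2\lesssim\|\nabla w\|_{L^2(D_4\setminus D_1)}$. Put $b=\delta+\sqrt K$ on $[-3,3]$. Then $b\lesssim1$, and Lemma 5.1 gives $\int b^2\lesssim\kappa$. As in (5.2),

$$\partial_tJ^v=\nabla J_0^v+W^v,\qquad|W^v|\le U(|f|+\nu),\qquad\|J_0^v\|_2+\|U\|_2\lesssim b. \tag{5.5}$$

Here we have subtracted from $J^v_0$ its value at infinity.

Call $t$ *regular* if $\delta(t)\le\delta_0$. At other times set $a=0$ and $\mathcal K=0$. The key estimate, uniform in $\theta$, is the following.

**Lemma 5.3.** *Let $Z_r(t,s)=\|P_r(\mathcal K(s)-\mathcal K(t))\|_2$. Then*
$$\int_{-2}^2\sum_{r\le r_0}\langle Z_r(t,\cdot)\rangle_r(t)^2\,dt\lesssim\kappa .$$

*Proof.* Put $\bar b=\langle b^{3/2}\rangle_r(t)^{2/3}$ and $b^*=(Mb^{3/2})^{2/3}$. Then $\int(b^*)^2\lesssim\kappa$, and $\bar b\lesssim b^*(s)$ whenever $|s-t|\le r$. Define $c_r(t)\ge0$ by
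$$c_r^2=\Gamma_r(|f|+|\nabla a|)+\iint_{|y-y'|\le40r}\Big(\frac{|y-y'|}r\Big)^{1/2}|\nabla f(y)||\nabla f(y')|\,dy\,dy' .$$
By (2.1) and (2.2), $\sum_rc_r^2\lesssim1$ at each time. We write $\varsigma_r$ for any function with $\int\sum_r\varsigma_r^2dt\lesssim\kappa$. Examples are $b^*c_r$, $\Gamma_r(\nu)$, $\|\mathcal S_rh\|_{(r)}$ and $\|\mathcal S_rJ_0^v\|_{(r)}$.

*Step 1: a weighted estimate.* Given $t,x,r$, choose $y_0$ to minimize $\int_{D(x,20r)}\omega^{1/2}|\nabla f(t)|$. The minimum is at most the total mass of $|\nabla f(t)|$ on this disc. It is also at most the average over $y_0$ with respect to that measure. Multiplying these two bounds shows that it is at most $c_r(t)$.

Sobolev's inequality, applied to a cutoff of $\omega^{1/2}f(t)$, now gives $\int_{D(x,10r)}\omega|f(t)|^2\lesssim c_r(t)^2$. For $|s-t|\le r$ put $z=b(t)+b(s)+\bar b$. By (5.3), and since $|\nabla v|\le\nu$ outside $D_1$,
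$$\int_{D(x,6r)}\omega|\nabla v(s)|^2\lesssim c_r(t)^2+z .$$
Apply the local estimate in (2.1) on a Whitney covering of $D(x,2r)\setminus\{y_0\}$, and sum. This gives
$$\|\omega f(s)\|_{L^{2,1}(D(x,2r))}\lesssim c_r(t)^2+c_r(s)^2+z .$$
For $F\in L^{2,\infty}$, we have thus bounded the supremum in $x$ of $\int_{D(x,2r)}\omega|f(s)||F|$. Its $\|\cdot\|_{r;1}$ norm is $\lesssim\|F\|_{2,\infty}$. Therefore

$$\Big\|\int_{D(x,2r)}\omega|f(s)||F|\Big\|_{(r)}\lesssim\|F\|_{2,\infty}\big(c_r(t)+c_r(s)+z^{1/2}\big). \tag{5.6}$$

*Step 2: two regular times.* Let $t,s$ be regular, with $|s-t|\le r$, and let $\mathsf D$ denote the difference between the values at $s$ and at $t$. Since $\partial_tX=\pm\Delta^{-1}dW^v$, Lemma 4.1(iv) gives
$$\|\mathsf DX\|_{2,\infty}+\|\mathsf Da\|_{2,\infty}\lesssim r\bar b .$$
A component of $rP_r\mathsf D\mathcal K(x)$ has the form $\int Y\cdot\mathsf D\mathcal K$, where $Y$ has mean zero and $rY$ is a bump adapted to $D(x,r)$. By (2.4) we may write $Y=Y'+\nabla^\perp\vartheta$, with $r|Y'|+|\vartheta|\lesssim\omega$. With $\bar a$ the mean of $a(t)$ on $D(x,2r)$,
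$$\mathsf D\mathcal K=[\mathsf Da,A(s)]+[a(t)-\bar a,\mathsf DA]+\big([\bar a,\mathsf DA]-\partial_\theta\mathsf DA\big).$$
There are four contributions. All spatial integrals below are over $D(x,2r)$.

1. The first term, tested with $Y'$, is bounded by $r^{-1}\int\omega|f(s)||\mathsf Da|$.

2. In the second term, $\mathsf DA$ is linear in $\nabla\mathsf DX$. Integrating by parts, and using (2.3) and Lemma 4.1(i), we get the bound
$$r^{-1}\gamma_r(\nabla a(t))\,\gamma_r(\mathsf DX)+r^{-1}\int\omega\big(|f(t)|+|\tilde B(t)|\big)|\mathsf DX| .$$

3. The third term is linear in $\mathsf Df=\int_t^s(\nabla J_0^v+W^v)-\mathsf Dh$, with bounded constant coefficients. Since $Y'$ has mean zero, it is bounded by
$$\mathcal S_rh(t)+\mathcal S_rh(s)+\Big\langle\mathcal S_rJ_0^v+\int\omega|W^v|\Big\rangle_r .$$

4. The field $\nabla^\perp\vartheta$ contributes at most $\int\omega(|d\mathcal K(t)|+|d\mathcal K(s)|)$.

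Take $\|\cdot\|_{(r)}$ norms. Every term containing $\omega|f|$ is estimated by (5.6), using (5.5) and Lemma 4.1(i). The first term in item 2 is $\lesssim\bar b\,c_r(t)^2$, by (2.2). The remaining terms involve $|\tilde B(t)||\mathsf DX|/r$, $U\nu$ and $\nu^2$, and we bound them by their $L^1$ norms. The result is

$$Z_r(t,s)\lesssim\varsigma_r(t)+\varsigma_r(s)+\langle\varsigma_r\rangle_r+b(s)c_r(t)+z^{3/2}. \tag{5.7}$$

Now repeat the computation with $\vartheta=0$ and $\omega=1$, using $\|P_r\mathsf Df\|_2\lesssim r^{-1}|\int_t^s\|W^v\|_1|$ in item 3. For any two regular times $s,s'\in[t-r,t+r]$, this gives

$$Z_r(s',s)\lesssim\bar b. \tag{5.8}$$

Finally, Lemma 4.1(ii) gives $\|P_r\mathcal K\|_2\lesssim c_r^4+\varsigma_r$. Since $\min(z^{3/2},\bar b,c^4)\le z^{3/4}\bar b^{1/4}c$, these three estimates imply

$$Z_r(t,s)\lesssim\varsigma_r(t)+\varsigma_r(s)+\langle\varsigma_r\rangle_r+b(s)c_r(t)+z^{3/4}\bar b^{1/4}\big(c_r(t)+c_r(s)\big). \tag{5.9}$$

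*Step 3: irregular times.* If $t$ is regular and $s$ is not, then $b(s)\gtrsim1$, and (5.9) follows from Lemma 4.1(ii).

Suppose that $s$ is regular and $t$ is not. Let $t'$ be a regular time nearest to $t$. By (5.8) and Lemma 4.1(ii),
$$Z_r(t,s)\lesssim\|P_r\mathcal K(t')\|_2+\min(\bar b,c_r(s)^4)+\varsigma_r(s).$$
Here $b(t)\gtrsim1$ and $\sum_r\|P_r\mathcal K(t')\|_2^2\lesssim1$. So (5.9) holds in this case too.

*Step 4: summation.* Average (5.9) in $s$. Every term is then bounded by $\varsigma_r+\langle\varsigma_r\rangle_r$, except for $b(t)^{3/4}M((b^*)^{1/4}c_r)(t)$. For this term, Hölder's inequality and the Fefferman–Stein vector valued maximal inequality in $L^8(\ell^2)$ give
$$\int b^{3/2}\sum_r\big(M((b^*)^{1/4}c_r)\big)^2dt\lesssim\|b\|_2^{3/2}\|b^*\|_2^{1/2}\lesssim\kappa .\qquad∎$$

*Proof of Proposition 5.2.* At regular times, Lemma 4.1(iii) gives $\int\chi\mathfrak e=8\pi k(t)+O(b)$. By (5.3), the left side varies by $O(\sqrt\kappa)$. Hence there is one integer $k$ such that $k(t)=k$ unless $b(t)\gtrsim1$. Consequently, for all $|t|\le3$,
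$$\int\chi\mathfrak e=8\pi k+\frac2\pi\iint\operatorname{tr}\big((\alpha-\beta*)\mathcal K\wedge h\big)\,d\theta+O(b^2).$$
It suffices to bound $\iint\zeta\,\mathcal K\cdot h\,dy\,dt$ for fixed $\theta$. The argument below applies equally to $*\mathcal K$.

Let $\mu(t)=\int_{D_4}|y|^2|\nabla w(t)|^2$. We first claim that

$$\|\mathcal K\|_{H^{-1}}+\|\mathcal K\|_{L^2(\mathbb R^2\setminus D_1)}\lesssim\sqrt{\mu(t)}+b. \tag{5.10}$$

Since $|\mathcal K|\lesssim|f|$, the right side bounds $\|\min(|y|,1)\mathcal K\|_2$. Let $Y\in H^1_0(D_2)$ be a vector field, let $\bar Y(|y|)$ be its mean on circles, and put $\vartheta=\pm y^\perp\cdot\bar Y$. For the appropriate sign, Poincaré's inequality on circles gives
$$\big\||y|^{-1}(Y-\nabla^\perp\vartheta)\big\|_2+\|\vartheta\|_\infty\lesssim\|Y\|_{H^1}.$$
Since $\|d\mathcal K\|_1\lesssim b$, the claim follows.

Fix $\chi_0\in C_c^\infty(D_3)$ with integral $1$, and put $\mathcal C=\nabla\Delta^{-1}(\chi G-\chi_0\int\chi G)$. By (5.1),
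$$h=\partial_t\mathcal C+\nabla\Delta^{-1}G_1+\nabla\Delta^{-1}\operatorname{div}R'+\nabla\Delta^{-1}\operatorname{div}(\chi R).$$
Here $G_1$ has compact support and mean zero, and $\|G_1\|_2\lesssim b$. The second and third terms are $O(b)$ in $L^2(\mathbb R^2)\cap H^1(D_{3/2})$, so by (5.10) they contribute $O(\kappa+\sqrt{\kappa\mu})$. The last term contributes $O(\eta)$. We also see that $\|\mathcal C\|_{H^1}+\|\partial_t\mathcal C\|_2\lesssim b$.

It remains to treat $\partial_t\mathcal C$. Insert $\sum\tilde P_rP_r=1$. The scales $r>r_0$ are again controlled by (5.10). For $r\le r_0$, put $F_r=\zeta P_r\mathcal K$, and let $\bar F_r$ be its mollification in time at scale $r$. The contribution of this scale is
$$\iint\tilde P_r\partial_t\mathcal C\cdot(F_r-\bar F_r)-\iint r^{-1}\tilde P_r\mathcal C\cdot r\partial_t\bar F_r .$$
At each time, the first factors have square sum $O(b^2)$. The second factors have $L^2$ norm at most $C\langle Z_r(t,\cdot)\rangle_r+Cr\|P_r\mathcal K(t)\|_2$. The Cauchy–Schwarz inequality, Lemma 5.3 and (5.10) finish the proof. ∎

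## 6. Limits of wave maps

Let $\mathcal O$ be $\mathbb R^{1+2}$ or $\{t>0\}$. Consider smooth wave maps $u_n$ on open sets exhausting $\mathcal O$, for metrics converging to $\mathbf m$ in $C^1_{loc}$, with energy at most $E$ on each slice. Along a subsequence, $u_n$ converges weakly to a map $u$, and $\langle\partial_\alpha u_n,\partial_\beta u_n\rangle$ converges to a nonnegative matrix of measures $H$. We call $(u,H)$ a *state*.

The tensor $T=H-\frac12\mathbf m\operatorname{tr}H$ is divergence free and satisfies the dominant energy condition. We write $e=T^{00}$, $p=(T^{0i})$ and $\sigma=(T^{ij})$. Then $\operatorname{tr}\sigma=H_{00}$ and $|p|^2\le2eH_{00}$. By the conservation laws, $e$, $p$ and $\partial u_n$ converge weakly on every slice, locally uniformly in time.

By a diagonal argument, the family of states is sequentially compact. It is invariant under dilations. On $\mathbb R^{1+2}$ it is also invariant under Poincaré transformations, after enlarging $E$.

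A *particle* of mass $m$ is a tensor $m\,U\otimes U\,ds$, where $ds$ is proper time on a line with future unit tangent $U$. Every divergence free symmetric tensor measure carried by a timelike line has this form, as one sees by testing with functions which vanish on the line.

**Lemma 6.1.** (i) *If a state on $\mathbb R^{1+2}$ has $H_{00}=0$, then $u=Q(x)$ is harmonic. Moreover, $T$ is the sum of $T[Q]$ and finitely many particles at rest, with masses in $8\pi\mathbb N$.*

(ii) *If a state has $H(S,S)=0$ in the cone $|x|<t$, then in this cone $T$ is a finite sum of particles on rays from the origin, with masses in $8\pi\mathbb N$.*

*Proof.* In case (ii), use the coordinates

$$(t,x)=e^\tau\Big(\frac{1+|y|^2}{1-|y|^2},\frac{2y}{1-|y|^2}\Big),\qquad|y|<1. \tag{6.1}$$

In both cases we are locally in the setting of Section 5, with maps $w_n$ for which $\int K\to0$. By (5.3), $\mathfrak e_n$ converges to a measure $\lambda$ which is independent of time. By Lemma 5.1, there are times at which $K\to0$ and $\operatorname{div}J_n\to0$ in $H^{-1}$. The weak limit $Q(y)$ is therefore weakly harmonic, hence smooth [H].

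Let $\lambda'=\lambda-\frac12|\nabla Q|^2$. At these times, $d(J_n-J_Q)$ equals $d(w_n-Q)^*\wedge d(w_n-Q)$, up to terms which tend to zero in $H^{-1}_{loc}$. By (2.1), for every cutoff $\varphi$,
$$\Big(\int\varphi^4d\lambda'\Big)^{1/2}\lesssim\int\varphi^2d\lambda' .$$
Thus every set of positive $\lambda'$ measure has measure bounded below, and $\lambda'$ is locally a finite sum of atoms.

Cut off $w_n$ on a small disc around an atom, as in Section 5.2, and rescale. The resulting $\delta$ is arbitrarily small if the disc is small and $n$ is large. By Lemma 4.1(iii), the atom lies in $8\pi\mathbb N$. The tensor $T-T[u]$ is conserved and carried by the corresponding lines, so it is a sum of particles. The energy bound limits their number.

It remains to show that $Q$ is constant in case (ii). Finiteness of the energy at $t=1$ gives $\int|\partial_{|y|}Q|^2(1-|y|)^{-1}dy<\infty$. The Pohozaev identity on circles gives the same bound for $\nabla Q$. So $\int_{|y|=s}|\nabla Q|^2\to0$ along a sequence $s\to1$. Hence $Q$ has constant trace, and its extension by this constant is weakly harmonic on $\mathbb R^2$. The extension is then smooth and real analytic, so it is constant. ∎

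A state on $\{t>0\}$ is *conical* if $e$ is supported in $|x|\le t$. A conical state satisfying the hypothesis of (ii) is a *particle state*. Its *mass* is the sum of the masses of its particles. A *blow-up* or *blow-down* is a limit of dilates at scales tending to $0$ or to $\infty$, respectively.

For $c>0$, put $S_c=S+c\partial_t$ and $\rho_c=((t+c)^2-|x|^2)^{1/2}$, and let $\rho=\rho_0$. For a conical state define
$$M_c(t)=\int\frac{(t+c)e-x\cdot p}{\rho_c},\qquad\Phi(t)=M_{s_0t}(t).$$
The constant $s_0>0$ is fixed so that $\theta_0:=E\sqrt{s_0/2}\le1$.

**Lemma 6.2.** *A conical state has $te=x\cdot p$ on $|x|=t$, and all its blow-ups and blow-downs are particle states. Let $m_-$ be the mass of a blow-up and $m_+$ that of a blow-down. Then*
$$\Phi\le m_-+2,\qquad\iint_{|x|<t}\rho^{-3}H(S,S)\le m_--m_+ .$$
*A particle state of mass $m$ satisfies $m\le\Phi\le m+1$.*

*Proof.* The multiplier $S_c/\rho_c$ gives
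$$M_c(t_1)-M_c(t_2)=\int_{t_1}^{t_2}\!\!\int\rho_c^{-3}H(S_c,S_c).$$
Letting $t_1\to0$ shows that $M_c\le E$. Letting $c\to0$ gives $te=x\cdot p$ on the boundary, and $\iint_{|x|<t}\rho^{-3}H(S,S)\le E$. This integral is scale invariant, so it vanishes for every blow-up and blow-down.

For $0\le c\le c'$ we have $\rho_{c'}\ge\max(\rho_c,\sqrt{2c't})$. Hence
$$M_{c'}(t)\le M_c(t)+E\sqrt{c'/2t},$$
where $M_0$ is integrated over the open cone. For a particle state, $M_0=m\le M_c$, and so $m\le\Phi\le m+\theta_0$.

In general, for $t_1\le t_2$ and $c=s_0t_1$,
$$\Phi(t_2)+\int_{t_1}^{t_2}\!\!\int\rho_c^{-3}H(S_c,S_c)\le\Phi(t_1)+\theta_0 .$$
Letting $t_1\to0$ along the blow-up sequence gives $\Phi\le m_-+2\theta_0$. Letting also $t_2\to\infty$ bounds the integral in the lemma by $m_--m_++2\theta_0$. The last bound is valid for every $s_0$, so we may let $s_0\to0$ in it. ∎

For a smooth wave map, define $\Phi$ by the same formula, with a cutoff in $x/t$ which equals $1$ on $D_1$ and has compact support in $D_{1+s_0}$. Then $0\le\Phi\lesssim1$.

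We say that $u$ is *$L$-conical at scale $R$* if, after dilating $R$ to $1$, the following hold on $[1/L,L]\times D_{2L}$:

- $u$ is a smooth wave map for a metric within $1/L$ of $\mathbf m$ in $C^1$;
- the energy on each slice is at most $E$;
- the energy on each slice in $|x|\ge t+1/L$ is at most $1/L$.

Given $L_0$, let $m(R)$ be the least $m\in8\pi\mathbb Z$ such that $\Phi\le m+4$ on $[R/L_0,R]$.

**Lemma 6.3.** *There is $L_0=L_0(E)\ge2$ with the following properties.*

(i) *If $u$ is $L_0$-conical at scale $R$, then $m(2R)\le m(R)$.*

(ii) *Let $L_n\to\infty$. Suppose that $u_n$ is $L_n$-conical at scale $1$, and that $m(R)=m$ for all dyadic $R\in[1/L_n,L_n]$. Then every limit of $u_n$ is a particle state of mass $m$.*

*Proof.* If (i) failed for all $L_0$, we would obtain a conical state and $m\in8\pi\mathbb Z$ with $\Phi\le m+4$ on $(0,1]$, and $\Phi\ge m+4$ somewhere on $[1,2]$. The first inequality gives $m_-\le m+4$, hence $m_-\le m$. Then $\Phi\le m+2$ everywhere, which is a contradiction.

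In (ii), the limit is conical, and $m_-\le m$ in the same way. If $m_+<m$, then $\Phi\le m_++2$ on some interval $[R/L_0,R]$ with $R$ dyadic. This would give $m(R)<m$ for large $n$. So $m_+\ge m\ge m_-$, and Lemma 6.2 concludes the proof. ∎

## 7. Rigidity

**Proposition 7.1.** *Suppose that a state on $\mathbb R^{1+2}$ has total energy $m\in8\pi\mathbb N$. Suppose also that, for each $\epsilon>0$, $e(t)(\{|x|>\epsilon|t|\})\to0$ as $t\to\pm\infty$. Then $H_{00}=0$.*

*Proof.* Let $\varpi(x)=|x|^2/(1+|x|^2)$, and put
$$\mu(R)=\sup_{|t|\le R}\int\varpi(x/R)\,de(t),\qquad\bar\mu(R)=\sup_{R'\ge R}\mu(R').$$
By hypothesis, $\bar\mu(R)\to0$. Test the virial identity $\partial_t(x\cdot p)+\operatorname{div}(\sigma x)=H_{00}$ with the square of a cutoff, and use $|p|^2\le2eH_{00}$. This gives

$$\iint_{|t|,|x|<R}H_{00}\lesssim R\,\mu(2R). \tag{7.1}$$

It therefore suffices to prove that $\bar\mu(R)\lesssim R^{-3/2}$. We may assume $\bar\mu>0$.

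Let $R_n\to\infty$ and $\mu_n=\bar\mu(R_n)$. We will show that, along a subsequence,

$$\limsup\ \mu(2R_n)/\mu_n\le\tfrac14 . \tag{7.2}$$

This implies $\bar\mu(2R)\le2^{-3/2}\bar\mu(R)$ for large $R$, as required.

Let $H^n$ be the state with the scale $R_n$ dilated to $1$. Then

$$\int\varpi(x/s)\,de^n(t)\le\mu_n\qquad\text{for }s\ge1,\ |t|\le s. \tag{7.3}$$

Choose smooth wave maps $u_n$ approximating $H^n$ so well that, on compact sets, the errors in the metric and in the weak convergence are $o(\mu_n)$. We pass to subsequences without comment.

*Step 1: the limit away from the axis $x=0$.* On $\{x\ne0\}$, let $H^n/\mu_n\to H^\infty$ and $\mu_n^{-1/2}u_n^*du_n\rightharpoonup j$. By (7.3) and Poincaré's inequality, $u_n$ is locally $O(\sqrt{\mu_n})$ in spacetime $BMO$. By [CLMS], $du_n^*\wedge du_n=O(\mu_n)$ in $H^{-1}_{loc}$. So $j$ is closed and divergence free, and the div–curl lemma gives
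$$H^\infty=\langle j,j\rangle+H',\qquad H'\ge0,\qquad\operatorname{tr}H'=0 .$$
Since $j$ has finite energy in $|x|>1$, it has no circulation around the axis. Thus $j=dv$, with $\Box v=0$ for $x\ne0$.

By (7.1) and (7.3), $v_t$ and $|x|\nabla v$ are locally square integrable across the axis. After mollifying in time, $\Delta v=v_{tt}\in L^2_{loc}$, so the only possible singularity of $v$ is a multiple of $\log|x|$. Its coefficient vanishes, as we see by testing (1.1) with functions which are independent of $x$ near the axis. So $v$ is a free wave. By Hardy's inequality $v\in L^2_{loc}$, and the identity
$$\iint\varphi\,(|\nabla v|^2-|v_t|^2)=\frac12\iint|v|^2\,\Box\varphi,\qquad\Box=\Delta-\partial_t^2,$$
shows that $v$ has finite energy.

It follows that $H'$ is conserved for $x\ne0$. Its components satisfy $\sigma'\ge0$ and $\operatorname{tr}\sigma'=e'=H'_{00}$. By (7.1), $e'$ is locally finite up to the axis. The same is then true of $e^\infty$. So the conservation laws for $H'$ may be tested with vector fields which vanish on the axis.

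*Step 2: the axis.* The measures $|x|^2e^n$, $x\cdot p^n$, $H^n_{00}$ and $\sigma^n(x,x)$ are locally $O(\mu_n)$. Divide by $\mu_n$, and denote the parts of the limits carried by the axis by $2\mathcal I$, $\mathcal V$, $\mathcal W$ and $\mathcal Z$. These are measures in $t$.

Test the conservation laws with $|x|^2\partial_t$, $x\cdot\nabla$ and $|x|^2x\cdot\nabla$, cut off to $|x|<s$, and let $s\to0$. The boundary terms vanish because $e^\infty$ is locally finite. We obtain
$$\mathcal I'=\mathcal V,\qquad\mathcal V'=\mathcal W,\qquad\mathcal Z=0 .$$
Since $H(x,x)=\sigma(x,x)+|x|^2(e-H_{00})$, the axis part of $H^n(x,x)/\mu_n$ is $2\mathcal I$. Positivity of $H^n$ gives
$$\begin{pmatrix}\mathcal I''&-\mathcal I'\\-\mathcal I'&2\mathcal I\end{pmatrix}\ge0 .$$
Hence $\sqrt{\mathcal I}$ is convex; this is the analog of Sundman's inequality in celestial mechanics. By (7.3), $2\mathcal I(t)\le\max(1,t^2)$. So, for some $c\ge0$,
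$$s^{-2}\mathcal I(st)\to c\,t^2\qquad\text{on }t>0,\text{ as }s\to\infty .$$

*Step 3: the radiation leaves the interior of the cone.* We claim that, for each $C>1$,

$$\frac1s\int_{s/C}^{Cs}e^\infty(t)\big(\{0<|x|\le0.9\,t\}\big)\,dt\to0\qquad(s\to\infty). \tag{7.4}$$

For the finite energy free wave $v$ this is standard. For $H'$, let $\psi$ increase from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$. Put $Y(t)=t^{-1}\int\psi(t-|x|)\,x\cdot p'$. By the dominant energy condition,
$$Y'\ge t^{-2}\int\psi(t-|x|)\,(t-|x|)\,e'-\int\psi'(t-|x|)\Big(e'-\frac x{|x|}\cdot p'\Big).$$
The last term is integrable on $[2,\infty)$, since it is the rate of decrease of $\int(1-\psi(t-|x|))e'$. By (7.1), $Y$ has bounded means on dyadic intervals. So the first term on the right is integrable too, and (7.4) follows.

*Step 4: the Łojasiewicz inequality.* Apply Proposition 5.2 to $u_n$ in the coordinates (6.1), on the region $|\tau-\log s|\le4$, $|y|\le\frac12$, with $y$ dilated by $8$. This region lies in $|x|\le0.8\,t$. By (7.3), the quantity $\mu$ in that proposition is $O(\mu_n)$, uniformly for large $s$.

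The axis part of $H^n(S,S)/\mu_n$ is $t^2\mathcal I''-2t\mathcal I'+2\mathcal I$, which vanishes when $\mathcal I=ct^2$. With (7.4), this gives
$$\lim_{s\to\infty}\limsup_{n\to\infty}\kappa/\mu_n=0 .$$

We now compute the energy. Put $\Lambda(\rho)=\rho^{-3}\zeta(\log(\rho/s))$, so that $\int t^2\Lambda(t)\,dt=1$. Up to $o(\mu_n)$,
$$\iint\zeta\chi\,\mathfrak e=\iint\Lambda(\rho)\,\chi\,\big(t^2e^n-2t\,x\cdot p^n+\sigma^n(x,x)\big)\,dx\,dt .$$
Near the axis, $\Lambda(\rho)=\Lambda(t)-\frac{|x|^2}{2t}\Lambda'(t)+O(|x|^4)$. Since the total energy is $m$, Step 2 and (7.4) give
$$\frac1{\mu_n}\Big(m-\iint\zeta\chi\,\mathfrak e\Big)=\frac1{\mu_n}\iint t^2\Lambda(t)(1-\chi)\,e^n+\int\big(t\Lambda'\mathcal I+2t\Lambda\mathcal I'\big)\,dt+o(1).$$
Here $o(1)$ refers to the limit $n\to\infty$ followed by $s\to\infty$. The first term on the right is nonnegative, and the second tends to $c$. By Proposition 5.2, the left side is $o(1)$. Therefore $c=0$, and the first term on the right is $o(1)$. The same conclusions hold for negative times.

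*Step 5: conclusion.* Step 4 and (7.4) show that the normalized energy off the axis tends to zero along sequences $t\to\pm\infty$. This includes any energy escaping to spatial infinity as $n\to\infty$. By finite speed of propagation, none escapes. Conservation of energy shows that $v$ is constant. Also,
$$\frac d{dt}\int\frac x{\langle x\rangle}\cdot p'\ge\int\langle x\rangle^{-3}e',$$
so $H'=0$. Finally, $\sqrt{\mathcal I}$ is convex and $o(|t|)$, so $\mathcal I$ is constant.

Hence $\mu_n^{-1}\int\varpi(x/s)\,de^n(t)\to2\mathcal I/s^2$ in distributions. The convergence is locally uniform in $t$, because (7.1) and (7.3) bound the time derivatives of these functions in $L^2_{loc}$. Taking $s=1$ gives $2\mathcal I\le1$. Taking $s=2$ then gives (7.2). ∎

## 8. Decomposition of the solution

### 8.1. Inside a particle

**Lemma 8.1.** *Suppose that $u_n$ converges on $\mathbb R^{1+2}$ to a single particle through the origin, with velocity $\ell$ and mass $m\in8\pi\mathbb N$. Along a subsequence, there are pairwise orthogonal sequences $(x_n^j,\lambda_n^j)\to(0,0)$ and nonconstant harmonic maps $Q^j$, with $\sum E(Q^j)=m$, such that*
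$$\partial u_n(0)-\sum_j\frac1{\lambda^j_n}(\partial Q^j_\ell)\Big(0,\frac{\cdot-x_n^j}{\lambda_n^j}\Big)\to0\quad\text{in }L^2(D_1).$$

*Proof.* It suffices to obtain the $\partial Q^j_\ell(0)$ as weak limits of $\partial u_n(0)$ at orthogonal centers and scales, with $\sum E(Q^j)=m$. Indeed, their energies then add up to the limiting energy $\gamma_\ell m$, and the remainder tends to zero by Hilbert space orthogonality. We use induction on $m$.

Let $D(x_n,\lambda_n)$ be a smallest disc, with center in $\bar D_1$, on which $u_n(0)$ has energy $\gamma_\ell m-1/(4L_0)$. Then $x_n\to0$ and $\lambda_n\to0$. Translate $x_n$ to the origin. By the energy inequality, for large $n$, $u_n$ is $L_0$-conical in both time directions at all scales in $[2L_0\lambda_n,1]$.

Let $T'$ be a limit of $u_n$ at scale $\lambda_n$, and let $P$ be its total energy-momentum. Let $U$ be the unit tangent of the particle. Then $mU-P$ is causal and future directed, or zero. Every blow-down of $T'$ to the future is a conical state with energy-momentum $P$.

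Suppose that such a blow-down is a particle state, of mass $m'$. By a diagonal argument, it is a limit of $u_n$ at scales $R_n$ with $\lambda_n\ll R_n\ll1$. Then $m(R_n)\le m'$. Lemma 6.3(i) propagates this bound up to scale $1$, where $\Phi\ge m-o(1)$. Therefore
$$m\le m'\le-\mathbf m(P,U)\le m .$$
Equality forces $P=mU$, and it forces the blow-down to be the single particle with mass $m$ and velocity $\ell$.

The blow-ups and blow-downs of any blow-down of $T'$ are again blow-downs of $T'$. So they all have mass $m$, and Lemma 6.2 shows that every blow-down of $T'$ is this particle. The same holds in the past.

In the rest frame of $U$, the state $T'$ thus has total energy $m$ and satisfies the hypothesis of Proposition 7.1. By Lemma 6.1(i), $T'$ consists of $Q_\ell$, for a possibly constant harmonic map $Q$, and of particles with velocity $\ell$ and masses $m_i\in8\pi\mathbb N$. Moreover $E(Q)+\sum m_i=m$.

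By the minimality of $\lambda_n$, each $m_i<m$. Dilating slowly around the $i$th particle gives a sequence which converges to that particle alone, and the induction hypothesis applies to it. The resulting profiles, together with $Q$ if it is nonconstant, have the required properties. ∎

### 8.2. Proof of Theorems 1.2 and 1.3

Recall the radius $\mathfrak r$ from Remark 2. In the curved case, we use coordinates around the relevant point in which $\mathbf g$ equals $\mathbf m$ at that point and the time slices are unchanged. Only scales bounded by the diameter occur in that case.

**Lemma 8.2.** *There are $M_0$ and $\delta_1>0$, depending only on $E$, $\varepsilon$ (and $\mathbf g$), such that the following holds for every point $z_0$ of the domain. For all but $M_0$ dyadic scales $R$,*
$$\mathfrak r(z)\ge\delta_1R\qquad\text{whenever }R\le|z-z_0|\le2R .$$

*Proof.* Otherwise, there are wave maps $u_n$, with $z_0=0$, which have at least $2n$ *bad* scales. This means scales $R$ for which the annulus contains a point with $\mathfrak r<R/n$. Reversing time if necessary, we may assume that for $n$ of these scales the point has $t\ge0$.

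Given $L$, all but $C(L)$ dyadic scales $R$ have these three properties:

- the energy at $t=0$ in $\{R/2L\le|x|\le4LR\}$ is at most $1/2L$;
- the metric, rescaled by $R$, is within $L^{-3}$ of $\mathbf m$ in $C^1$ on the ball of radius $10L$;
- the right endpoint of $I$ is not in $[R/L,LR]$.

Let $L_n\to\infty$ slowly. There is then a block of consecutive dyadic scales which have these properties for $L=L_n$, and which contains an unbounded number of bad scales.

If $I$ ends before $R/L_n$ for the scales of the block, choose any bad scale $R_n$ in it. Otherwise, the energy inequality shows that $u_n$ is $L_n$-conical throughout the block. By Lemma 6.3(i), $m(R)$ is monotone there, and it takes boundedly many values. So we can choose a bad scale $R_n$ in the middle of a sub-block, of length tending to infinity, on which $m(R)$ is constant. By Lemma 6.3(ii), the limit at scale $R_n$ is a particle state.

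Dilate $R_n$ to $1$. We obtain points $z_n\to z_*=(t_*,x_*)\ne0$ with $\mathfrak r(z_n)\to0$. There are three cases.

1. Suppose that $t_*=0$, or that $z_*$ lies neither on a particle nor on the light cone. Then the energy near $z_*$ tends to zero; when $t_*=0$ this follows from the first property above and finite speed of propagation. So Definition 1.1(b) holds with $k=0$ on a disc of fixed radius.

2. Suppose that $|x_*|=t_*>0$, and let $\omega=x_*/|x_*|$. By Lemma 6.2, the mass of $e-p\cdot\omega$ on $D(x_*,s)$ is $O(s)$ for small $s$. This density is half the integrand in Definition 1.1(a). So (a) holds on a disc of fixed radius for large $n$.

3. Suppose that $z_*$ lies on a particle. Dilate slowly around $z_n$ and apply Lemma 8.1. The rest of a fixed small disc carries vanishing energy. So (b) holds on that disc along a subsequence.

Each case contradicts $\mathfrak r(z_n)\to0$. ∎

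Suppose first that $I$ is compact. Then $\inf\mathfrak r>0$, since small discs carry small energy. We may assume that this infimum is finite.

Choose $z_1$ with $\mathfrak r(z_1)\le2\inf\mathfrak r$. Given $z_1,\dots,z_j$, consider the set
$$\Big\{z:\ \mathfrak r(z)<\tfrac{\delta_1}4\operatorname{dist}(z,\{z_1,\dots,z_j\})\Big\}.$$
If it is nonempty, choose $z_{j+1}$ in it, with $\mathfrak r(z_{j+1})$ at most twice the infimum of $\mathfrak r$ over this set. For $i\ne j$, we then have $\mathfrak r(z_i)<\frac{\delta_1}2|z_i-z_j|$. By Lemma 8.2, each chosen point sees all the others in at most $M_0$ dyadic annuli.

A finite set with this property has at most $C^{M_0}$ elements. Indeed, cover it by $C$ pieces, each of diameter at most one eighth of the diameter of the set. Every point sees some other point at a distance of at least half that diameter. So, within its own piece, it sees at most $M_0-1$ annuli, and the claim follows by induction.

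The selection therefore stops after at most $N=C^{M_0}$ steps. The resulting set $Z$ satisfies $\mathfrak r\ge\frac{\delta_1}4\operatorname{dist}(\cdot,Z)$, and we take $\delta=\delta_1/8$.

For a general interval $I$, exhaust it by compact intervals. Pass to a subsequence along which each of the at most $N$ points converges or escapes to infinity, and let $Z$ be the set of limits. This proves Theorems 1.2 and 1.3. ∎

### 8.3. Proof of Corollary 1.4

Translate $x_0$ to the origin. If $T=\infty$, finite speed of propagation shows that, for each $L$, $u$ is $L$-conical at all large scales.

If $T<\infty$, reverse time so that the vertex is at $t=0$ and $u$ is defined for $t>0$. For $t<t_0$, the energy in $\{t<|x|<t+r\}$ is at most its value at time $t_0$, plus the flux through $|x|=t$ during $(0,t_0)$. This is small if we choose first $t_0$ and then $r$ small. Hence $u$ is $L$-conical at all small scales.

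In either case, Lemma 6.3(i) shows that $m(R)$ is eventually equal to a constant $m$ along dyadic scales. By Lemma 6.3(ii), every limit at the scales $R(t_n)$ is a particle state of mass $m$. Applying Lemma 8.1 at each particle gives the decomposition. ∎

## References

[AL] F. Almgren, E. Lieb, Singularities of energy minimizing maps from the ball to the sphere, *Ann. of Math.* 128 (1988).

[B] M. Benaïm, Dynamics of stochastic approximation algorithms, *Séminaire de Probabilités XXXIII* (1999).

[BB] J. Bourgain, H. Brezis, On the equation div Y = f and application to control of phases, *J. Amer. Math. Soc.* 16 (2003).

[CN] J. Cheeger, A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, *Ann. of Math.* 182 (2015).

[CHS] X. Chen, J. Holmer, S. Shen, Conformal soliton resolution for the 3D energy-critical wave equation: elliptic and geometric equivalences, arXiv:2612.11685.

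[CLMS] R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, Compensated compactness and Hardy spaces, *J. Math. Pures Appl.* 72 (1993).

[CKLS] R. Côte, C. Kenig, A. Lawrie, W. Schlag, Characterization of large energy solutions of the equivariant wave map problem II, *Amer. J. Math.* 137 (2015).

[DJKM] T. Duyckaerts, H. Jia, C. Kenig, F. Merle, Universality of blow up profile for small blow up solutions to the energy critical wave map equation, arXiv:1612.04927.

[DKMM] T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, Soliton resolution for critical co-rotational wave maps and radial cubic wave equation, *Comm. Math. Phys.* 391 (2022).

[E] L. C. Evans, Partial regularity for stationary harmonic maps into spheres, *Arch. Rational Mech. Anal.* 116 (1991).

[GJT] C. Gavrus, C. Jao, D. Tataru, Wave maps on (1+2)-dimensional curved spacetimes, *Anal. PDE* 14 (2021).

[G] R. Grinis, Quantization of time-like energy for wave maps into spheres, arXiv:1601.07452.

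[H] F. Hélein, *Harmonic Maps, Conservation Laws and Moving Frames*, Cambridge, 2002.

[HK] S. Hwang, K. Kim, Construction of infinite time bubble tower solutions to critical wave maps equation, arXiv:2603.01793.

[JL] J. Jendrej, A. Lawrie, Soliton resolution for energy-critical wave maps in the equivariant case, *J. Amer. Math. Soc.* 38 (2025).

[KP] J. Krieger, J. M. Palacios, Long finite time bubble trees for two co-rotational wave maps, arXiv:2602.22825.

[LR] F.-H. Lin, T. Rivière, Energy quantization for harmonic maps, *Duke Math. J.* 111 (2002).

[NV] A. Naber, D. Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, *Ann. of Math.* 185 (2017).

[P] M. Pillai, Global, non-scattering solutions to the energy critical wave maps equation, arXiv:2010.08086.

[ST] J. Sterbenz, D. Tataru, Regularity of wave-maps in dimension 2+1, *Comm. Math. Phys.* 298 (2010).

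[T] T. Tao, Global regularity of wave maps II, *Comm. Math. Phys.* 224 (2001).

[To] P. Topping, Repulsion and quantization in almost-harmonic maps, and asymptotics of the harmonic map flow, *Ann. of Math.* 159 (2004).

[U] K. Uhlenbeck, Harmonic maps into Lie groups, *J. Differential Geom.* 30 (1989).

[V] G. Valli, On the energy spectrum of harmonic 2-spheres in unitary groups, *Topology* 27 (1988).

[W] A. Waldron, Łojasiewicz inequalities for maps of the 2-sphere, arXiv:2312.16686.

[Wi] M. Wilson, The intrinsic square function, *Rev. Mat. Iberoam.* 23 (2007).
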